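\documentclass[10pt, letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{nn}[theorem]{}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bH}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\hAut}{\mathrm{hAut}_{\ast}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Map}{\mathrm{Map}}
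\newcommand{\Top}{\mathrm{Top}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Si}{\Sigma^{\infty}}
\newcommand{\Oi}{\Omega^{\infty}}

\title[Concordance stability in even dimensions]{Concordance stability in even dimensions \\ a torsion approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use smooth parametrized torsion to show that if $M$ is a disc, or any compact simply connected
spin manifold, of even dimension $d\geq 8$, then the map from the space of concordances of $M$ to
the stable concordance space is $(d-4)$-connected. The result is integral. Igusa's stability theorem
gives a range of about $d/3$.
\end{abstract}

\maketitle

\section{Introduction}

\begin{nn}
In the last decade much has been learned about diffeomorphisms of manifolds in degrees which lie
beyond the reach of classical concordance theory. That theory studies the space $C(M)$ of smooth
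concordances of a compact $d$-manifold by means of the stabilization map
$$C(M)\to \cC(M):=\operatorname{hocolim}_{N}C(M\times I^{N}).$$
Waldhausen identified the target in terms of the algebraic $K$-theory of spaces \cite{Wal,WJR},
and Igusa proved that the map is $k$-connected if $d\geq\max(2k+7,3k+4)$ \cite{Igusa}.
It is a long-standing problem to decide how far beyond degree $d/3$ the space $C(M)$ is still
described by $K$-theory.

The progress on this problem has been rational, or local at large primes. Krannich \cite{Krannich}
computed $\pi_{\ast}C(D^{2n})$ in degrees up to about $2n$ at primes which are large compared with $n$.
Krannich and Randal-Williams \cite{KRW} showed that the rational stable range for discs of dimension
$d\geq 10$ is $d-4$. Goodwillie, Krannich and Kupers \cite{GKK} carried this over to simply connected
spin manifolds. For the integral statement, Igusa's bound is the best one that we know of.

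Our goal is to remove the localization in even dimensions. We prove (Theorem \ref{MAIN}) that
\emph{if $M$ is a compact simply connected spin manifold of even dimension $d\geq 8$, then
$C(M)\to\cC(M)$ is $(d-4)$-connected.} In particular
$$\pi_{j}C(D^{d})\cong \Wh_{j+2}(\ast)\qquad\text{for } d\geq 8 \text{ even and } j\leq d-5,$$
where $\Wh$ is the smooth Whitehead spectrum. In odd dimensions we obtain only half of the
corresponding statement: for a disc, stabilization is split surjective on $\pi_{j}$ for $j\leq d-6$.
We do not prove injectivity in that case.

The comparison with $K$-theory will be made by smooth torsion, a construction due to Dwyer, Weiss and
Williams \cite{DWW} and developed by Badzioch, Dorabia{\l}a and Williams \cite{BDW}. For a smooth
bundle over $B$ the Becker-Gottlieb transfer lifts the $K$-theory class of the fibers:
$$
\xymatrix{
 & QS^{0}\ar[d]^{a} \\
B\ar[ur]^{p^{!}}\ar[r]_{\chi} & A(\ast)
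}
$$
A contraction of $\chi$ therefore produces a map from $B$ to the homotopy fiber of $a$. In \cite{BDW}
this is made explicit using Waldhausen's manifold approach, in which both $QS^{0}$ and $A(\ast)$ are
built from manifolds of arbitrarily large dimension. We will keep the dimension fixed, and use the
handlebodies $V_{g}=\natural^{g}(S^{n}\times D^{n+1})$. There is a fiber sequence whose total space
$\cV_{g}$ classifies framed $V_{g}$-bundles, whose base $\cU_{g}$ is the classifying space of the
invertible framed self-embeddings of $V_{g}$, and whose fiber is close to $BC(D^{2n})$. A theorem of
Botvinnik and Perlmutter \cite{BP} says that for $g\to\infty$ the space $\cV_{g}$ has the homology
of a component of $QS^{0}$. We show that $\cU_{g}$ has the homology of a component of $A(\ast)$ in
degrees up to $2n-2$. It follows that in about this range torsion is a complete invariant of families
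of concordances.

The use of such fiber sequences goes back to Weiss \cite{WeissP} and Kupers \cite{Kupers}, and the
theorem of Botvinnik and Perlmutter was applied to concordances in \cite{Krannich,KRW}. What is new
here is the integral computation of the homology of $\cU_{g}$. The difficulty is that the homotopy
groups of $\cU_{g}$ are representations of $\GL_{g}(\Z)$ which contain Frobenius twists at small
primes, so that a weight argument cannot be applied to them one at a time. We avoid passing to these
groups. Instead we filter by spectra of the form
$(P^{\wedge a}\wedge (P^{\vee})^{\wedge b})_{hG}$, where $P$ is a wedge of $g$ sphere spectra and $G$
is finite. If $a\neq b$, the stable homology with coefficients in such a spectrum vanishes at every
prime, and terms with $a=b$ occur only in high degrees.
\end{nn}

\begin{nn}{\bf Organization of the paper.}
Section \ref{CONC} collects the facts about concordances that we use. In \S\ref{SMALL} we prove
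the vanishing result just mentioned, and we derive from it a criterion for a map to be a homology
equivalence in a range. The spaces $\cV_{g}$ and $\cU_{g}$ are introduced in \S\ref{HANDLE}.
In Section \ref{LIN} we apply the criterion to the linearization map $\cU_{g}\to B\GL_{g}(\bS)$.
The torsion of concordances of a disc is studied in \S\ref{TORSION}, and the stability theorem is
deduced in \S\ref{RANGE}.
\end{nn}

\section{Concordances}
\label{CONC}

\begin{nn}{\bf Conventions.}
Fibers, limits and colimits are meant in the homotopy sense, and categories are $\infty$-categories.
A spectrum is $i$-connective if its homotopy groups vanish below degree $i$. A map is $c$-connected if
its fibers are $(c-1)$-connected. It is homologically $c$-connected if its relative integral homology
vanishes in degrees $\leq c$. Throughout the paper
$$n\geq 4\qquad\text{and}\qquad m:=n-1.$$
\end{nn}

\begin{nn}{\bf Stabilization.}
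\label{STAB}
The space $C(M)$ is the group of diffeomorphisms of $M\times I$ which are the identity near
$M\times\{0\}\cup\partial M\times I$. Dropping the condition along $\partial M\times I$ (and rounding
corners) does not change its homotopy type. In this second model the stabilization map
$\sigma\colon C(M)\to C(M\times I)$ is the product with $\id_{I}$. If $M$ is simply connected and
of dimension at least $5$, then $C(M)$ is connected \cite{Cerf}. We denote the fiber of
$C(M)\to\cC(M)$ by $\Theta(M)$.
\end{nn}

\begin{nn}{\bf The stable theory.}
\label{STABLE}
Let $\Wh(X)$ be the cofiber of the assembly map from $\Si X_{+}$ to the $A$-theory spectrum of $X$,
and put $\Wh_{j}(X)=\pi_{j}\Wh(X)$. We need the following results.
\begin{enumerate}
\item There is a natural equivalence $\cC(M)\simeq\Omega^{\infty+2}\Wh(M)$. The assembly map has a
natural left inverse, and $A(\ast)\simeq\Z\times B\GL_{\infty}(\bS)^{+}$ \cite{Wal,WJR}.
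\item The groups $\Wh_{j}(\ast)$ are finitely generated \cite{Dwyer}. They vanish for $j\leq 2$
\cite{Wal}.
\item If $X$ is a finite wedge of $n$-spheres, then $\Wh_{j}(\ast)\to\Wh_{j}(X)$ is an isomorphism
for $j\leq 2n-2$. This is contained in the computation of the reduced $A$-theory of a suspension
$X=\Sigma Y$ in terms of the spectra $\Si\Sigma(Y^{\wedge r})_{hC_{r}}$, $r\geq 1$ \cite{BCC}:
the first of these is $\Si X$, and the others are $(2n-1)$-connective.
\end{enumerate}
\end{nn}

\begin{theorem}[Goodwillie, Krannich, Kupers]
\label{GKK}
Let $N\subseteq M$ be compact simply connected manifolds of dimension $d\geq 8$. If $M$ is obtained
from $N$ by attaching handles of index $\geq 3$, then $\Theta(N)\to\Theta(M)$ is $(d-3)$-connected.
\end{theorem}

\begin{proof}
It suffices to consider one handle. Its cocore has dimension $p\leq d-3$, and there is a fiber
sequence $C(N)\to C(M)\to CE(D^{p},M)$ whose base is the space of concordance embeddings. The main
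theorem of \cite{GKK} states that the stabilization map of $CE(D^{p},M)$ is $(2d-p-5)$-connected,
and likewise for the further stabilizations. Since $2d-p-5\geq d-2$, the claim follows.
\end{proof}

The next estimate is a form of a classical consequence of Morlet's disjunction lemma \cite{BLR}.

\begin{lemma}
\label{MORLET}
If $W$ is obtained from $D^{2n}$ by attaching $n$-handles, then $C(D^{2n})\to C(W)$ is
$(2n-4)$-connected.
\end{lemma}

\begin{proof}
The map $\cC(D^{2n})\to\cC(W)$ is $(2n-4)$-connected by \ref{STABLE}, and
$\Theta(D^{2n})\to\Theta(W)$ is $(2n-3)$-connected by Theorem \ref{GKK}.
\end{proof}

\section{Small spectra}
\label{SMALL}

\begin{nn}{\bf Tensor powers.}
Let $\cB_{g}=B\GL_{g}(\bS)$. This space parametrizes a tautological spectrum $P\simeq\bigvee^{g}\bS$
and its dual $P^{\vee}$. Put $H=\pi_{0}P\cong\Z^{g}$ and $H^{\vee}=\pi_{0}P^{\vee}$. For a spectrum $A$
and $a,b\geq 0$ we define a spectrum over $\cB_{g}$ by
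$$P^{a,b}(A):=A\wedge P^{\wedge a}\wedge (P^{\vee})^{\wedge b}.$$
If $A$ is the Eilenberg-MacLane spectrum of a group $A_{0}$, then $P^{a,b}(A)$ is the
Eilenberg-MacLane spectrum of the local system $A_{0}\otimes H^{\otimes a}\otimes(H^{\vee})^{\otimes b}$.
The colimit of a spectrum $L$ parametrized by a space $Y$ will be denoted by $L_{hY}$.
\end{nn}

\begin{lemma}[Dwyer]
\label{DWYER}
Let $F$ be a polynomial bifunctor from finitely generated free abelian groups to abelian groups,
contravariant in one variable and covariant in the other. For each $i$ the stabilization maps between
the groups $H_{i}(\cB_{g};F(H,H))$ are isomorphisms for large $g$.
\end{lemma}

\begin{proof}
For $B\GL_{g}(\Z)$ in place of $\cB_{g}$ this is the twisted stability theorem of \cite{Dwyer}.
We pass up the Postnikov tower of $\cB_{g}$, proving the statement for all $F$ at each stage.
For $j\geq 2$ the group $\pi_{j}\cB_{g}=H^{\vee}\otimes H\otimes\pi_{j-1}\bS$ is a polynomial
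bifunctor, hence so is $H_{q}(K(\pi_{j}\cB_{g},j);F)$. The Serre spectral sequence gives the
inductive step. Only finitely many stages affect a given $H_{i}$.
\end{proof}

\begin{proposition}
\label{VANISH}
Let $a\neq b$ and $c\geq 0$. For large $g$ the spectrum $P^{a,b}(\bS)_{h\cB_{g}}$ is $c$-connective.
\end{proposition}

For discrete rings, results of this kind are due to Betley and to Scorichenko \cite{Betley,FP}.
The shearing argument below adapts a device of Quillen \cite{Quillen}.

\begin{proof}
Duality is a self-equivalence of $\cB_{g}$ which interchanges $a$ and $b$, so we may assume that $a>b$.
The spectrum is connective, and its homology is
$H_{\ast}(\cB_{g};H^{\otimes a}\otimes(H^{\vee})^{\otimes b})$. By Lemma \ref{DWYER} it suffices to
show that this homology vanishes in the colimit over $g$.

Fix $N\geq 1$. Consider the additive category whose objects $x$ are finite wedges $P$ of copies of
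$\bS$, equipped with $b$ maps $P\to\Sigma^{N}P$. The functor
$x\mapsto(\Oi\Sigma^{N}P)^{a-b}$ preserves finite products. Hence its category of elements $(x,v)$
has finite products, given by $(x,v)\oplus(x',v')=(x\oplus x',(v,v'))$. The space $\mathcal Z$ of
objects of this last category is therefore an $E_{\infty}$-monoid. Its components are
$$\mathcal Z_{g}=(Z_{1}^{\,b}\times Z_{2}^{\,a-b})_{h\GL_{g}(\bS)},\qquad
Z_{1}=\Oi\Sigma^{N}(P\wedge P^{\vee}),\quad Z_{2}=\Oi\Sigma^{N}P.$$
Let $e\colon\mathcal Z\to\mathcal Z$ send $(x,v)$ to $(x,0)$. The natural automorphism
$\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$ of $x\oplus x$ gives a natural equivalence
$$(x,v)\oplus(x,v)\simeq(x,v)\oplus(x,0).$$
If $\gamma$ is the map from $\mathcal Z$ to its group completion, then $\gamma+\gamma\simeq\gamma+\gamma e$,
and so $\gamma\simeq\gamma e$. By the group completion theorem \cite{MS}, the map $e$ induces the
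identity on $\operatorname{colim}_{g}H_{\ast}(\mathcal Z_{g})$. In other words, the inclusion of the
locus $v=0$ is a homology equivalence in the colimit.

By the natural stable splitting of a product, the suspension spectrum of the cofiber of this inclusion
contains $(\Si Z_{1}^{\wedge b}\wedge Z_{2}^{\wedge(a-b)})_{h\cB_{g}}$ as a summand, compatibly with
stabilization. The homology of this summand therefore vanishes in the colimit. The evaluation map
$$\Sigma^{-aN}\Si Z_{1}^{\wedge b}\wedge Z_{2}^{\wedge(a-b)}\to P^{a,b}(\bS)$$
is $N$-connected. Since $N$ was arbitrary, this completes the proof.
\end{proof}

\begin{nn}{\bf Small spectra.}
By a \emph{family} $Y$ we mean a sequence of connected spaces $Y_{g}$ with maps $Y_{g}\to\cB_{g}$.
A spectrum over $Y$ is a sequence of spectra parametrized by the spaces $Y_{g}$. No maps relating
different values of $g$ are required, and we usually omit $g$ from the notation. A spectrum over $Y$
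is \emph{elementary} if it is of one of the following types, where $i\geq 0$, $a$ and $b$ do not
depend on $g$:
\begin{itemize}
\item[(a)] a spectrum whose fibers are $2m$-connective;
\item[(b)] $P^{a,b}(A)$, where $A$ is $i$-connective, $a>b$ and $i+(b-a)m\geq 0$;
\item[(c)] $P^{a,b}(A)$, where $A$ is $i$-connective, $a\leq b$ and $i+(b-a)m\geq 2m$.
\end{itemize}
A spectrum over $Y$ is \emph{small} if it can be built from elementary ones by finitely many
extensions. Small spectra are connective. We call $Y$ \emph{admissible} if for every small $L$ the
spectrum $L_{hY_{g}}$ is $2m$-connective for all large $g$. It is enough to check this for types (b)
and (c). The family $\cB$ is admissible. Indeed, for $a\neq b$ we can apply Proposition \ref{VANISH},
and a spectrum of type (c) with $a=b$ is also of type (a).
\end{nn}

\begin{lemma}
\label{CLOSURE}
Suspensions and smash products of small spectra are small. If a finite group $G$ acts on a small
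spectrum $L$ over $Y$, then $L_{hG}$ is small. If $L$ is small, then so is
$\Sigma^{-1}\Si\Oi\Sigma L$. If $L$ is small and $1$-connective, then $\Si\Oi L$ is small.
\end{lemma}

\begin{proof}
Suspension preserves each of the three types. A smash product of elementary spectra with a factor of
type (a) has type (a). For the other types, the number $i+(b-a)m$ is non-negative and is additive under
smash products. If a product has $a\leq b$, then so does one of its factors, and this number is then at
least $2m$. Hence products of elementary spectra are elementary.

Choose a model of $EG$ with finitely many cells in each dimension. Its skeleta filter $L_{hG}$ with
quotients which are finite sums of copies of $\Sigma^{p}L$ for $p<2m$, and with a last quotient of
type (a).

For a $1$-connective spectrum $L'$, the Goodwillie tower of $\Si\Oi L'$ has layers
$(L'^{\wedge r})_{h\Sigma_{r}}$, and the map from $\Si\Oi L'$ to its $r$-th stage has $r$-connective
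fiber \cite{AK}. The tower is natural in $L'$. The last two statements follow by taking
$L'=\Sigma L$ and $L'=L$.
\end{proof}

\begin{nn}{\bf Small maps.}
Let $f\colon Y\to Y'$ be a map of families over $\cB$. The projection $Y\times_{Y'}Y\to Y$ with its
diagonal section is a pointed space over $Y$, which we denote by $F_{f}$. Its value at $y$ is the
fiber of $f$ through $y$, based at $y$. We say that $f$ is \emph{small} if $F_{f}$ is connected and
$\Sigma^{-1}\Si F_{f}$ is small.
\end{nn}

\begin{lemma}
\label{CRITERION}
A map $f$ with connected fibers is small in each of the following cases:
\begin{enumerate}
\item $F_{f}\simeq\Oi\Sigma L$ as pointed spaces over $Y$, where $L$ is small;
\item there is a $2m$-connected map $\Omega F_{f}\to\Oi L$ of pointed spaces over $Y$, where $L$ is
small and $1$-connective.
\end{enumerate}
\end{lemma}

\begin{proof}
The first case is contained in Lemma \ref{CLOSURE}. In the second case $\Si\Omega F_{f}$ is an
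extension of $\Si\Oi L$ by a spectrum of type (a), so it is small. The bar construction gives a
filtration of $\Sigma^{-1}\Si F_{f}$ with quotients $\Sigma^{p-1}(\Si\Omega F_{f})^{\wedge p}$, $p\geq 1$.
These are small, and those with $p>2m$ combine to a spectrum of type (a).
\end{proof}

Notice that in (2) the map need not be a loop map, and that $L=0$ is allowed.

\begin{proposition}
\label{COMPARE}
Let $f\colon Y\to Y'$ be a small map, and let $Y'$ be admissible. Then $Y$ is admissible, and
$Y_{g}\to Y'_{g}$ is homologically $(2m+1)$-connected for large $g$.
\end{proposition}

\begin{proof}
The space $Y'$ is the realization of the \v{C}ech nerve of $f$. Let $L$ be a connective spectrum over
$Y'$. Comparing the nerve with the constant simplicial space $Y$, we see that the cofiber of
$L_{hY}\to L_{hY'}$ is the realization of a simplicial spectrum with terms
$$K_{p}=\bigl(L\wedge\Si(F_{f}^{\times p})\bigr)_{hY}.$$
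All these terms are connective, and $K_{0}=0$. If $c\leq 2m$ and $K_{p}$ is $(c+1)$-connective for
$p\leq 2m+1$, then the realization is $(c+2)$-connective. Observe also that
$\Sigma^{-1}\Si(F_{f}^{\times p})$ is small, since it is a finite sum of spectra
$\Sigma^{s-1}(\Sigma^{-1}\Si F_{f})^{\wedge s}$ with $s\geq 1$.

We show by induction on $c\leq 2m$ that the colimit of each small spectrum over $Y$ is $c$-connective
for large $g$. This is clear for $c=0$. Assume it for some $c<2m$, and let $L$ be of type (b) or (c),
so that $L$ is defined over $Y'$. Each $\Sigma^{-1}K_{p}$ is the colimit of a small spectrum. Hence
for large $g$ the cofiber of $L_{hY}\to L_{hY'}$ is $(c+2)$-connective. The spectrum $L_{hY'}$ is
$(c+1)$-connective because $Y'$ is admissible. So $L_{hY}$ is $(c+1)$-connective, which completes the
induction.

Finally, take $L=\bS$ and $c=2m$. We find that the cofiber of $\Si Y_{+}\to\Si Y'_{+}$ is
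$(2m+2)$-connective for large $g$.
\end{proof}

\section{Handlebodies}
\label{HANDLE}

\begin{nn}{\bf Diffeomorphisms and self-embeddings.}
Let $V_{g}=\natural^{g}(S^{n}\times D^{n+1})$, framed by its standard embedding in $\R^{2n+1}$. Fix a
disc $\partial_{0}V_{g}\cong D^{2n}$ in its boundary, and let $W_{g}$ be the closure of the rest of the
boundary. The manifold $W_{g}$ is a disc with $2g$ handles of index $n$. Let $\Diff_{0}(V_{g})$ be the
group of diffeomorphisms which are the identity near $\partial_{0}V_{g}$. It acts on the space of
framings which are standard near $\partial_{0}V_{g}$. We define $\cV_{g}$ to be the component of the
standard framing in the homotopy orbits of this action.

Next, let $\cM$ be the category of framed $(2n+1)$-manifolds whose boundary is identified with $\R^{2n}$,
the framing being standard there. A morphism $U\to U'$ is an embedding which fixes the boundary,
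together with a path, relative to the boundary, from the pulled back framing to the framing of $U$. The
manifold $U_{g}:=V_{g}\setminus W_{g}$ is an object of $\cM$, and we put
$$\cU_{g}:=B\Aut_{\cM}(U_{g}).$$
As a pointed space $U_{g}$ is equivalent to $X_{g}:=\bigvee^{g}S^{n}$. Passing to homotopy types, and
then to $P=\Sigma^{-n}\Si X_{g}$, we obtain the \emph{linearization map}
$$\lambda\colon\cU_{g}\to B\hAut(X_{g})\to\cB_{g}.$$
\end{nn}

\begin{lemma}
\label{WEISS}
If an endomorphism of $U_{g}$ is a homotopy equivalence, then its underlying embedding is isotopic to
an element of $\Diff_{0}(V_{g})$, and so it is invertible in $\cM$. There is a fiber sequence
$$BC(W_{g})\to\cV_{g}\to\cU_{g}.$$
\end{lemma}

\begin{proof}
Let $V'\subseteq U_{g}$ be the complement of an open collar of $W_{g}$. Relative to the boundary,
restriction $\Emb(U_{g},U_{g})\to\Emb(V',U_{g})$ is an equivalence. By isotopy extension, the map
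$\Diff_{0}(V_{g})\to\Emb(V',U_{g})$ is a fibration, and its fiber over the inclusion is $C(W_{g})$.
Suppose that $e\colon V'\to U_{g}$ is a homotopy equivalence. By the van Kampen theorem, excision and
duality, the closure of $V_{g}\setminus e(V')$ is a simply connected $h$-cobordism. It is therefore
trivial, so $e$ extends to a diffeomorphism of $V_{g}$. This proves the first statement, and gives a
fiber sequence of classifying spaces without framings. The asserted sequence is its pullback to $\cU_{g}$.
\end{proof}

\begin{nn}{\bf Boundary connected sum.}
Up to equivalence, self-embeddings of $U_{g}$ may be replaced by self-embeddings of $V_{g}$ which are the
identity near $\partial_{0}V_{g}$. Boundary connected sum at a point of
$\partial_{0}V_{g}\cap W_{g}$ then gives compatible maps $\cV_{h}\times\cV_{g}\to\cV_{h+g}$ and
$\cU_{h}\times\cU_{g}\to\cU_{h+g}$. For $h=1$ we obtain stabilization maps between the fiber sequences
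of Lemma \ref{WEISS}. For $h=0$ we have $\cU_{0}\simeq\ast$ and $\cV_{0}\simeq BC(D^{2n})$, and we obtain
a map
$$\iota\colon BC(D^{2n})\to BC(W_{g}).$$
It is induced by the inclusion of a disc, and it commutes with stabilization up to homotopy.
\end{nn}

\begin{lemma}
\label{TRIVIAL}
The map $\iota$ is $(2n-3)$-connected, and $\pi_{1}\cU_{g}$ acts trivially on $H_{q}(BC(W_{g}))$ for
$q\leq 2n-3$.
\end{lemma}

\begin{proof}
The first statement is Lemma \ref{MORLET}. The map $\cV_{0}\times\cV_{g}\to\cV_{g}$ lies over $\cU_{g}$,
so the induced map
$$H_{q}(BC(D^{2n}))\otimes H_{0}(BC(W_{g}))\to H_{q}(BC(W_{g}))$$
is $\pi_{1}\cU_{g}$-equivariant. The action on its source is trivial, and the map is onto for $q\leq 2n-3$.
\end{proof}

Botvinnik and Perlmutter show that for $n\geq 4$, and for a tangential structure $B\to BO(2n+1)$ with
$B$ $n$-connected, the stable moduli space of the handlebodies $V_{g}$ with this structure has the
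homology of $Q_{0}(B_{+})$. We need the case of framings, in which $B$ is contractible
(see also \cite{KRW}).

\begin{theorem}[Botvinnik, Perlmutter \cite{BP}]
\label{BP}
There is an isomorphism
$$\operatorname{colim}_{g}H_{\ast}(\cV_{g};\Z)\cong H_{\ast}(Q_{0}S^{0};\Z).$$
\end{theorem}

\section{Linearization}
\label{LIN}

The purpose of this section is to prove the following theorem. We will do so by writing $\lambda$ as a
finite composition of small maps.

\begin{theorem}
\label{LINTHM}
For large $g$ the map $\lambda\colon\cU_{g}\to\cB_{g}$ is homologically $(2n-1)$-connected.
\end{theorem}

We write $X=X_{g}$ and $U=U_{g}$, so that $H=H_{n}(X)$.

\begin{lemma}
\label{HAUT}
The map $f\colon B\hAut(X)\to\cB$ is small.
\end{lemma}

\begin{proof}
Both spaces have fundamental group $\GL_{g}(\Z)$, so $F_{f}$ is connected. The space $\Omega F_{f}$ is
the fiber of $\Map_{\ast}(X,X)\to\Map_{\ast}(X,QX)$ over the inclusion. The James-Hopf map
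$QX\to Q((X\wedge X)_{h\Sigma_{2}})$ is natural and is naturally null on $X$. The resulting map from $X$
to its fiber is $(3n-2)$-connected. Since $X$ has dimension $n$, we get a natural $2m$-connected map
$\Omega F_{f}\to\Oi L$, where
$$L=\Sigma^{-1}(\Si X)^{\vee}\wedge(X\wedge X)_{h\Sigma_{2}}.$$
This is the spectrum of homotopy orbits for an action of $\Sigma_{2}$ on $P^{2,1}(\Sigma^{m}\bS)$, which is
elementary of type (b). Now apply Lemmas \ref{CLOSURE} and \ref{CRITERION}.
\end{proof}

\begin{nn}{\bf Embedding calculus.}
\label{CALC}
Let $\bH=\R^{2n}\times[0,\infty)$. Let $\cD_{r}\subseteq\cM$ be the full subcategory on the manifolds
$\bH\sqcup(S\times\R^{2n+1})$ with $|S|\leq r$. We denote such an object by $S$, and we write $[r]$ for
$\{1,\dots,r\}$. A morphism $S\to S'$ induces a pointed map $S_{+}\to S'_{+}$ on components, and it is
invertible exactly when this map is bijective. Because of the framings, $\Aut([r])\simeq\Sigma_{r}$.
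An endomorphism of $[r]$ which is not invertible factors through $\cD_{r-1}$.

Let $E_{r}$ be the presheaf $\Map_{\cM}(-,U)$ on $\cD_{r}$. Its value at $S$ is equivalent to the space of
configurations in $U$ indexed by $S$. For a presheaf $E$ on $\cD_{r}$, let $\mu E$ be the right Kan
extension of its restriction to $\cD_{r-1}$. Right Kan extension from $\cD_{r}$ to $\cM$ gives the
$r$-th Taylor approximation of \cite{WeissE}; see \cite{BW}. Framings play no role in this comparison,
since they do not change the slice categories $\cD_{r}/U$. We will use four facts.
\begin{enumerate}
\item The map $\Map_{\cM}(U,U)\to\Map(E_{3},E_{3})$ is $2m$-connected. Indeed, for a source of handle
dimension $k$ and a target of dimension $D\geq k+3$, the map from the space of embeddings to its $r$-th
approximation is $(r(D-k-2)+1-k)$-connected \cite{GW,GK}. Here $k=n$, $D=2n+1$ and $r=3$. The framed
version follows because the space of framings is a polynomial cofunctor of degree $\leq 1$.
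\item Presheaves on $\cD_{1}$ which are contractible on $\bH$ are the same as pointed spaces, and $E_{1}$
corresponds to $X$.
\item The space $\mu E([r])$ is the limit of the spaces $E(S)$ over the proper subsets $S$ of $[r]$
\cite{WeissE}.
\item Let $A$ be a $\Z[\Sigma_{r}]$-module, and let $\Delta$ denote the fat diagonal in a smash power.
The cofunctor which sends $U'\in\cM$ to the reduced cochain spectrum
$$\widetilde C^{\ast}\bigl(((U'/\partial U')^{\wedge r}/\Delta)_{h\Sigma_{r}};A\bigr)$$
is polynomial of degree $\leq r$, since it is built by limits from cochains on the powers $U'^{\,i}$
with $i\leq r$ \cite{WeissE}.
\end{enumerate}

The restriction to $\cD_{r}$ of the cofunctor in (4) is a presheaf of abelian groups, with value $A$ on
$[r]$ and value zero on $\cD_{r-1}$. For a presheaf of spaces $E$ on $\cD_{r}$, we write $C^{\ast}(E;A)$
for the cochain spectrum of $E$ with these coefficients, and $H^{i}(E;A)=\pi_{-i}C^{\ast}(E;A)$. By (4),
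$$H^{\ast}(E_{r};A)\cong\widetilde H^{\ast}((X^{\wedge r}/\Delta)_{h\Sigma_{r}};A).$$
The complex $X^{\wedge r}/\Delta$ has dimension $rn$, and $\Sigma_{r}$ acts freely on it away from the
basepoint. Hence
\begin{equation}
\label{DIM}
H^{i}(E_{r};A)=0\quad\text{for } i>rn.
\end{equation}
Moreover, for an abelian group $A_{0}$ we have an isomorphism, natural in $A_{0}$ and in $U$,
\begin{equation}
\label{FREE}
H^{\ast}(E_{r};\Z[\Sigma_{r}]\otimes A_{0})\cong\widetilde H^{\ast}(X^{\wedge r}/\Delta;A_{0}).
\end{equation}
For $r=2$ the right hand side is $(H^{\vee})^{\otimes 2}\otimes A_{0}$ in degree $2n$, it is
$H^{\vee}\otimes A_{0}$ in degree $n+1$, and it is zero otherwise. For $r=3$ it is
$(H^{\vee})^{\otimes 3}\otimes A_{0}$ in degree $3n$, and it is zero in all other degrees above $2n+1$.
\end{nn}

Let $\Phi_{r}$ be the fiber of $E_{r}([r])\to\mu E_{r}([r])$. The configuration space $E_{r}([r])$ is
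simply connected, so the homotopy groups of $\Phi_{r}$ carry commuting actions of $\Sigma_{r}$ and of
$\pi_{1}\cU$. Put $q_{2}=2n$ and $q_{3}=4n-1$.

\begin{lemma}
\label{PHI}
For $r=2,3$ the space $\Phi_{r}$ is $(q_{r}-1)$-connected. For $s<2m$ there is an isomorphism of
$\pi_{1}\cU$-modules
$$\pi_{q_{2}+s}\Phi_{2}\cong\pi_{s}\bS\oplus(H\otimes\pi_{s-m}\bS).$$
For $s<m$ the action of $\pi_{1}\cU$ on $\pi_{q_{3}+s}\Phi_{3}$ is trivial.
\end{lemma}

\begin{proof}
Represent an element of $\pi_{1}\cU$ by a diffeomorphism which fixes a collar, and choose the base
configuration in this collar. The complement in $U$ of $k$ points of the collar is equivalent to
$X\vee\bigvee^{k}S^{2n}$, and the diffeomorphism acts on it through its action on $X$. By
\ref{CALC}(3) and the Fadell-Neuwirth fibrations, $\Phi_{2}$ is the fiber of $X\vee S^{2n}\to X$.
Likewise $\Phi_{3}$ is the total fiber of the square of projections from $X\vee S^{2n}\vee S^{2n}$
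to $X$. Thus, naturally in $X$,
$$\Phi_{2}\simeq S^{2n}\wedge(\Omega X)_{+},\qquad
\Phi_{3}\simeq\operatorname{fib}(\Phi_{2}\vee\Phi_{2}\to\Phi_{2}\times\Phi_{2})
\simeq\Sigma\,\Omega\Phi_{2}\wedge\Omega\Phi_{2}.$$
This gives the connectivities. For $s<2m$ the group $\pi_{2n+s}\Phi_{2}$ is stable, and by the James
splitting the natural map $\Si\Omega X\to\Sigma^{-1}\Si X$ is an isomorphism on $\pi_{s}$. This proves
the formula for $\Phi_{2}$. Finally, the inclusion $\ast\to X$ induces a map
$\Sigma\,\Omega S^{2n}\wedge\Omega S^{2n}\to\Phi_{3}$ whose cofiber has no homology below degree
$q_{3}+m$. This map is onto on homotopy groups below that degree, and the action on its source is trivial.
\end{proof}

\begin{nn}{\bf The Postnikov tower.}
\label{TOWER}
Let $r=2$ or $3$, and write $E=E_{r}$. Factor $E\to\mu E$ objectwise as $E\to\tau_{q}E\to\mu E$, where
$\tau_{q}$ is the fiberwise $q$-th Postnikov section. This construction is functorial in $E$, it does not
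change the restriction to $\cD_{r-1}$, and $\tau_{q-1}\tau_{q}=\tau_{q-1}$. For $q\geq q_{r}-1$ put
$$Y^{r,q}:=B\Aut(\tau_{q}E),\qquad Y^{r,\infty}:=B\Aut(E).$$
By Lemma \ref{PHI} we have $\tau_{q_{r}-1}E=\mu E$. Since right Kan extension is fully faithful,
$Y^{3,q_{3}-1}=Y^{2,\infty}$ and $Y^{2,q_{2}-1}=B\hAut(X)$. For any large $t$ we get a factorization
of $\lambda$:
\begin{equation}
\label{FACTOR}
\cU\to Y^{3,\infty}\to Y^{3,t}\to\dots\to Y^{3,q_{3}-1}\to Y^{2,t}\to\dots\to Y^{2,q_{2}-1}\to\cB.
\end{equation}

The map $E\to\tau_{q}E$ has the unique lifting property with respect to maps with $q$-truncated fibers.
Applied to $\tau_{q}E\to\mu E$, this gives
$$\Map(\tau_{q}E,\tau_{q}E)\simeq\Map(E,\tau_{q}E).$$
For $q\geq q_{r}$, the fibers of $\tau_{q}E\to\tau_{q-1}E$ are Eilenberg-MacLane spaces. Their homotopy
groups form a coefficient system which vanishes on $\cD_{r-1}$. Since the values of our presheaves on
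$[r]$ are simply connected, this is the system associated in \ref{CALC} to the $\Sigma_{r}$-module
$\pi=\pi_{q}\Phi_{r}$. So the obstruction to lifting a map $E\to\tau_{q-1}E$ to $\tau_{q}E$ lies in
$H^{q+1}(E;\pi)$ \cite[\S7.2.2]{HTT}. This group vanishes by (\ref{DIM}), because $q\geq q_{r}\geq rn$.
The space of lifts is $\Oi\Sigma^{q}C^{\ast}(E;\pi)$, which is $(q-rn-1)$-connected.

We draw two conclusions. First, the map $\Map(E,E)\to\Map(\tau_{t}E,\tau_{t}E)$ is $2m$-connected for
$t\geq 3n+2m$. We fix such a $t$. Second, by \ref{CALC}(1) every endomorphism of one of the presheaves
in (\ref{FACTOR}) is induced by an endomorphism of $U$. By Lemma \ref{WEISS}, the latter is invertible as
soon as the induced map of $X$ is an equivalence. In particular $\pi_{1}\cU$ maps onto the fundamental
group of every space in (\ref{FACTOR}), and all maps in (\ref{FACTOR}) have connected fibers.
\end{nn}

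The module $\pi=\pi_{q}\Phi_{r}$ is determined functorially by the presheaf $\tau_{q}E$. For
$q\geq q_{r}$ we can therefore define a spectrum $\Lambda^{r,q}$ over $Y^{r,q}$ as the connective cover
of $\Sigma^{q}C^{\ast}(\tau_{q}E;\pi)$.

\begin{lemma}
\label{LAYER}
The spectrum $\Lambda^{r,q}$ is small. It is $1$-connective unless $(r,q)=(2,2n)$.
\end{lemma}

\begin{proof}
For a local system $A$ of $\Z[\Sigma_{r}]$-modules on $Y^{r,q}$, let $\Lambda(A)$ be the connective
cover of $\Sigma^{q}C^{\ast}(\tau_{q}E;A)$. On the fiber over the basepoint, the restriction map
$\Lambda(A)\to\Sigma^{q}C^{\ast}(E;A)$ is an equivalence. Indeed, it is an equivalence on $\Oi$ by the
unique lifting property, and its target is $(q-rn)$-connective by (\ref{DIM}). This proves the second
statement. It also shows that $\Lambda$ sends short exact sequences to cofiber sequences.

Let $C_{\bullet}$ be a resolution of $\Z$ by finitely generated free $\Z[\Sigma_{r}]$-modules. Then
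$C_{\bullet}\otimes\pi$ is a resolution of $\pi$ by local systems. Hence $\Lambda(\pi)$ is an iterated
extension of the spectra $\Sigma^{p}\Lambda(C_{p}\otimes\pi)$ with $p<2m$ and of one spectrum of type (a).
Each $C_{p}\otimes\pi$ is a finite sum of copies of $\Z[\Sigma_{r}]\otimes\pi$, where now $\Sigma_{r}$
acts on the first factor only. So it suffices to prove that $\Lambda(\Z[\Sigma_{r}]\otimes\pi)$ is small.

This spectrum has finitely many Postnikov layers. Each of them is determined by a module over
$\pi_{1}Y^{r,q}$, and this module can be identified after restriction to $\pi_{1}\cU$. Write $q=q_{r}+s$.
By (\ref{FREE}) and Lemma \ref{PHI}, the homotopy groups in degrees below $2m$ are sums of the following
modules, where $A_{0}$ stands for a group with trivial action:
$$
\begin{array}{c|c|c}
r & \text{module} & \text{degree} \\ \hline
2 & A_{0}\otimes(H^{\vee})^{\otimes 2} & s \\
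2 & A_{0}\otimes H\otimes(H^{\vee})^{\otimes 2} & s,\ \text{where } s\geq m \\
2 & A_{0}\otimes H^{\vee} & m+s \\
3 & A_{0}\otimes(H^{\vee})^{\otimes 3} & m+s
\end{array}
$$
The remaining groups lie in degrees $\geq 2m$. For $r=2$ they arise only when $s\geq 2m$, or in degree
$m+s$ with $s\geq m$. For $r=3$ they arise in degree $m+s$ with $s\geq m$, or in degrees at least
$q-2n-1=2m+s$. Every row of the table gives a Postnikov layer of type (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{LINTHM}]
Since $\cB$ is admissible and $2m+1=2n-1$, by Proposition \ref{COMPARE} it is enough to show that each
map in (\ref{FACTOR}) is small. For the last one this is Lemma \ref{HAUT}. For the maps
$\cU\to Y^{3,\infty}$ and $Y^{r,\infty}\to Y^{r,t}$, the loop space of the fiber is $(2m-1)$-connected,
and Lemma \ref{CRITERION}(2) applies with $L=0$.

Consider $f\colon Y^{r,q}\to Y^{r,q-1}$. By \ref{TOWER}, every endomorphism of $\tau_{q}E$ over
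$\tau_{q-1}E$ is invertible. So $\Omega F_{f}$ is the space of sections of the projection
$$\tau_{q}E\times_{\tau_{q-1}E}\tau_{q}E\to\tau_{q}E.$$
The diagonal section identifies this projection naturally with the pointed Eilenberg-MacLane object
$K(\pi,q)$ over $\tau_{q}E$. Therefore $\Omega F_{f}\simeq\Oi\Lambda^{r,q}$ as pointed spaces over
$Y^{r,q}$. If $(r,q)\neq(2,2n)$, then $f$ is small by Lemmas \ref{LAYER} and \ref{CRITERION}(2).

If $(r,q)=(2,2n)$, then $\Omega F_{f}$ is not connected, and we have to identify $F_{f}$ itself. Here
$\tau_{q-1}E=\mu E$ and $\pi\cong\Z$. By Lemma \ref{PHI} and \ref{TOWER}, every endomorphism of
$\tau_{q}E$ over $\mu E$ acts trivially on $\pi$. So $F_{f}$ is a component of the space of
$K(\pi,q)$-fibrations over $\mu E$ equipped with an identification of their coefficient system with $\pi$.
By the classification of such fibrations \cite[\S7.2.2]{HTT}, this space is naturally equivalent to
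$\Oi\Sigma^{q+1}C^{\ast}(\mu E;\pi)$. Subtracting the $k$-invariant of the basepoint, we obtain an
equivalence $F_{f}\simeq\Oi\Sigma\Lambda'$ of pointed spaces over $Y^{2,2n}$, where $\Lambda'$ is the
connective cover of $\Sigma^{q}C^{\ast}(\mu E;\pi)$.

The restriction map $\Lambda'\to\Lambda^{2,2n}$ induces on $\Oi$ the inclusion of those endomorphisms of
$\tau_{q}E$ over $\mu E$ which act trivially on $\pi$ into the space of all of them. As we have just
seen, this is an equivalence. Hence $f$ is small by Lemmas \ref{LAYER} and \ref{CRITERION}(1).
\end{proof}

\section{Smooth torsion}
\label{TORSION}

\begin{nn}{\bf The torsion of a concordance.}
\label{TORDEF}
A fibration over $B$ with finite fibers has a parametrized Euler characteristic $\chi\colon B\to A(\ast)$.
By the index theorem of \cite[\S8]{DWW}, for a bundle of compact smooth manifolds $\chi$ is homotopic to
the composition of the Becker-Gottlieb transfer $p^{!}\colon B\to QS^{0}$ with the assembly map
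$a\colon QS^{0}\to A(\ast)$; see also \cite[\S4]{BDW}. Fix $N\geq 0$, and apply this to the universal
bundle with fiber $V_{g}\times I^{N}$, trivialized along $\partial_{0}V_{g}\times I^{N}$. We get a
commutative diagram
\begin{equation}
\label{SQUARE}
\xymatrix{
\cV_{g}\ar[r]\ar[d] & B\Diff_{0}(V_{g}\times I^{N})\ar[r]^-{p^{!}}\ar[d] & QS^{0}\ar[d]^{a} \\
\cU_{g}\ar[r] & B\hAut(X_{g})\ar[r]_-{\chi} & A(\ast)
}
\end{equation}
By additivity $\chi=1+(-1)^{n}[P]$, where $[P]$ is induced by the canonical map $\cB_{g}\to A(\ast)$.
From now on we replace $QS^{0}$ and $A(\ast)$ by the components which are hit. The map $a$ is a principal
fibration, and its fiber $\Omega\Wh:=\Omega^{\infty+1}\Wh(\ast)$ is simply connected. Passing to vertical
fibers we obtain the \emph{smooth torsion}
$$\tau\colon BC(D^{2n})\overset{\iota}{\longrightarrow}BC(W_{g})\longrightarrow\Omega\Wh.$$
Forming boundary connected sums commutes with taking the product with $I^{N}$, and
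$\Diff_{0}(V_{0}\times I^{N})\simeq C(D^{2n+N})$ by \ref{STAB}. Hence the map from $BC(D^{2n})$ to the fiber
of the middle column factors through the $N$-fold stabilization. The same is then true of $\tau$:
\begin{equation}
\label{TAUFACTOR}
\tau\colon BC(D^{2n})\overset{\sigma^{N}}{\longrightarrow}BC(D^{2n+N})
\overset{\tau'}{\longrightarrow}\Omega\Wh.
\end{equation}
\end{nn}

\begin{lemma}
\label{ROWS}
For large $g$, the lower row $\cU_{g}\to A(\ast)$ of (\ref{SQUARE}) is homologically $(2n-1)$-connected,
and the upper row $\cV_{g}\to QS^{0}$ is homologically $(2n-3)$-connected.
\end{lemma}

\begin{proof}
The first statement follows from Theorem \ref{LINTHM}, Lemma \ref{DWYER} and \ref{STABLE}(1).
The first two of these also show that $\cU_{g}\to\cU_{g+1}$ is homologically $(2n-2)$-connected for
large $g$.

By Lemma \ref{TRIVIAL}, the map of fibers $BC(W_{g})\to BC(W_{g+1})$ is homologically $(2n-3)$-connected,
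and the homology of these fibers forms constant local systems in degrees $\leq 2n-3$. The Serre spectral
sequence now shows that $\cV_{g}\to\cV_{g+1}$ is homologically $(2n-3)$-connected for large $g$. By
Theorem \ref{BP}, for $i\leq 2n-4$ and large $g$ the group $H_{i}(\cV_{g})$ is then abstractly isomorphic
to the finitely generated group $H_{i}(QS^{0})$. It therefore suffices to prove that
$H_{i}(\cV_{g})\to H_{i}(QS^{0})$ is onto for $i\leq 2n-3$.

Let $R_{g}$ be the space of unordered configurations of $g$ little discs in $W_{0}\cong D^{2n}$.
Attaching a copy of $V_{1}$ to $V_{0}$ along each disc defines a map $R_{g}\to\cV_{g}$. Its composition
with the map to $\cB_{g}$ is the composition $R_{g}\to B\Sigma_{g}\to\cB_{g}$ given by permutation matrices.
Let $\beta\colon R_{g}\to B\Sigma_{g}\to \Oi\bS$ be the canonical map. Then the composition
$R_{g}\to\cV_{g}\to A(\ast)$ is homotopic to $a\circ(1+(-1)^{n}\beta)$. Since $a$ has a left inverse,
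$R_{g}\to\cV_{g}\to QS^{0}$ is homotopic to $1+(-1)^{n}\beta$. The map $R_{g}\to B\Sigma_{g}$ is
$(2n-1)$-connected. By the Barratt-Priddy-Quillen theorem, $1+(-1)^{n}\beta$ is therefore onto on
homology in degrees $\leq 2n-1$ for large $g$.
\end{proof}

\begin{theorem}
\label{TORTHM}
For large $g$ the smooth torsion $\tau\colon BC(D^{2n})\to\Omega\Wh$ is $(2n-3)$-connected.
\end{theorem}

\begin{proof}
Let $\overline{\cV}\to\cU_{g}$ be the pullback of the principal fibration $a$. By Lemma \ref{ROWS} and the
Serre spectral sequence, $\overline{\cV}\to QS^{0}$ is homologically $(2n-1)$-connected. The second part
of that lemma then shows that $\cV_{g}\to\overline{\cV}$ is homologically $(2n-3)$-connected. This last map
lies over $\cU_{g}$, so there is a spectral sequence
$$H_{p}\bigl(\cU_{g};H_{q}(\Omega\Wh,BC(W_{g}))\bigr)\Longrightarrow H_{p+q}(\overline{\cV},\cV_{g}).$$
Suppose that $H_{q}(\Omega\Wh,BC(W_{g}))\neq 0$ for some $q\leq 2n-3$, and take the least such $q$.
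The spectral sequence shows that the $\pi_{1}\cU_{g}$-coinvariants of this module vanish. On the other
hand, the module is an extension of a submodule of $H_{q-1}(BC(W_{g}))$ by a quotient of
$H_{q}(\Omega\Wh)$. The action on both is trivial, by Lemma \ref{TRIVIAL} and because $a$ is principal.
A non-zero module of this kind has non-zero coinvariants, which is a contradiction.

Hence $BC(W_{g})\to\Omega\Wh$ is homologically $(2n-3)$-connected. By Lemma \ref{TRIVIAL} the same holds
for $\tau$. The source and the target of $\tau$ are simply connected, so Whitehead's theorem completes
the proof.
\end{proof}

\section{The stable range}
\label{RANGE}

It remains to pass from torsion to the stabilization map, and from discs to other manifolds.

\begin{theorem}
\label{MAIN}
Let $M$ be a compact simply connected spin manifold of even dimension $d\geq 8$, possibly with boundary.
Then $C(M)\to\cC(M)$ is $(d-4)$-connected. In particular $\pi_{j}C(M)\cong\Wh_{j+2}(M)$ for $j\leq d-5$.
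\end{theorem}

\begin{proof}
Write $d=2n$, and suppose first that $M=D^{2n}$. By Igusa's theorem we can choose $N$ so that
$BC(D^{2n+N})\to B\cC(D^{2n})$ is $2n$-connected. Let $j\leq 2n-3$. By \ref{STABLE}, the source and the
target of the homomorphism
$$\tau'_{\ast}\colon\pi_{j}BC(D^{2n+N})\to\pi_{j}\Omega\Wh$$
from (\ref{TAUFACTOR}) are isomorphic finitely generated abelian groups. This homomorphism is onto by
Theorem \ref{TORTHM}, so it is an isomorphism. Applying Theorem \ref{TORTHM} again, we see that
$\sigma^{N}$ is $(2n-3)$-connected on classifying spaces. Thus $C(D^{d})\to\cC(D^{d})$ is
$(d-4)$-connected, that is, $\Theta(D^{d})$ is $(d-5)$-connected.

For the general case we argue as in \cite{GKK}. The manifold $M$ has a handle decomposition with one
$0$-handle and no $1$-handles. Let $M'$ be the union of its handles of index $\leq 2$. Since $M$ is spin,
$M'$ is a boundary connected sum of copies of $S^{2}\times D^{d-2}$. So both $M$ and $D^{d}$ are obtained
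from $M'$ by attaching handles of index $\geq 3$. By Theorem \ref{GKK}, the spaces $\Theta(M)$,
$\Theta(M')$ and $\Theta(D^{d})$ have the same homotopy groups in degrees $\leq d-4$.
\end{proof}

\begin{corollary}
\label{ODD}
For odd $d\geq 9$ the map $\pi_{j}C(D^{d})\to\pi_{j}\cC(D^{d})$ is split surjective for $j\leq d-6$,
and it is surjective for $j=d-5$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{MAIN} to the composition $C(D^{d-1})\to C(D^{d})\to\cC(D^{d})$.
\end{proof}

\begin{nn}{\bf Two consequences.}
Smoothing theory identifies $\pi_{j}C(D^{d})$ with the relative group
$\pi_{j+d+2}(\Top(d+1)/\Top(d),S^{d})$; see \cite{Wal}. For even $d\geq 8$ we therefore obtain
$$\pi_{d+i}\bigl(\Top(d+1)/\Top(d),S^{d}\bigr)\cong\Wh_{i}(\ast)\qquad\text{for } 2\leq i\leq d-3.$$

The theorem also locates torsion classes in lower dimensions than before. For example, Rognes
\cite{Rognes} showed that $\Wh_{4p-2}(\ast)$ contains $\Z/p$ for every regular prime $p\geq 5$. By
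Theorem \ref{MAIN} and Corollary \ref{ODD}, the group $\pi_{4p-4}C(D^{d})$ contains a copy of $\Z/p$ which
survives stabilization, for every $d\geq 4p+2$. Igusa's theorem reaches this degree only when $d$ is
about $12p$.
\end{nn}

\begin{remark}
The restriction to even $d$ comes from Theorem \ref{BP}, which concerns handlebodies of odd dimension.
Since we have not proved injectivity for odd $d$, Theorem \ref{MAIN} does not show that the single
stabilization $C(M)\to C(M\times I)$ is $(d-4)$-connected. It does show this for
$C(M)\to C(M\times I^{2})$. We also make no claim that $d-4$ is the best possible range in even
dimensions.
\end{remark}

\end{document}
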